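\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Col}{Col}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dn}{{\downarrow}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Permutation groups on binary homogeneous structures]{Permutation groups on binary homogeneous structures\\ with a Ramsey expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

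\begin{abstract}
Let $\M$ be a finitely bounded homogeneous structure with binary relations which has an $\omega$-categorical Ramsey expansion. We prove that $\M$, and every structure interpretable in $\M$, has only finitely many first-order reducts up to interdefinability. Thus Thomas' conjecture, which was recently refuted in general, holds for this class. We assume neither primitivity nor stability nor NIP.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{reduct} of a structure $\M$ is a structure on the same domain whose relations are first-order definable in $\M$. We count reducts up to interdefinability. For countable $\omega$-categorical $\M$, this amounts to counting the closed permutation groups which contain $\Aut(\M)$.

Thomas~\cite{Thomas91} conjectured that a countable homogeneous structure in a finite relational language has finitely many reducts. Most of the evidence came from classifications for particular structures: the rational order~\cite{Cameron}, also with constants~\cite{JZ}, the random graph~\cite{Thomas91}, the random partial order~\cite{Poset}, the random ordered graph~\cite{BPP}, and the Henson digraphs~\cite{AK}. Several of these use the Ramsey-theoretic method of Bodirsky and Pinsker~\cite{BP}. Finiteness theorems for abstractly defined classes were obtained by Simon~\cite{Simon} for primitive NIP structures of rank one, and by Bodirsky and Bodor~\cite{BB} and Bodor~\cite{Bodor} for structures of slow orbit growth.

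Vector spaces show how delicate the question is. Bodor, Pinsker, Schiffer and Szab\'o~\cite{BPSS} proved finiteness for countable vector spaces over prime fields of odd order, whereas naming one vector produces infinitely many reducts~\cite{BCS}. Very recently, Carnevale, Feller, Karl and Pinsker~\cite{CFKP} refuted the conjecture itself, building on an example of Bodirsky, Hubi\v{c}ka and Kone\v{c}n\'y~\cite{BHK}. Their structure is finitely bounded, has relations of arity four, and has no $\omega$-categorical Ramsey expansion. This leaves the problem of finding a general reason for the finiteness observed in the classical examples. We give one.

\begin{theorem}\label{thm:main}
Let $\M$ be a countable finitely bounded homogeneous structure in a finite language of unary and binary relations. If $\M$ has an $\omega$-categorical Ramsey expansion, then only finitely many closed permutation groups contain $\Aut(\M)$.
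\end{theorem}

Since $\M$ may define arbitrary equivalence relations, the theorem also applies to actions on tuples.

\begin{corollary}\label{cor:main}
Every structure which is interpretable with parameters in a structure as in Theorem~\ref{thm:main} has finitely many reducts.
\end{corollary}

The hypotheses hold for the rational order, the random graph, the Henson graphs, the random tournament and the random partial order. They also hold for their usual ordered expansions, for generic structures with several linear orders, and for the Urysohn spaces with distances in $\{0,\dots,n\}$; see~\cite{HN} for the Ramsey expansions. Corollary~\ref{cor:main} covers all of these with any finite number of constants, and in all their actions on tuples and on sets of a fixed finite size. By Lachlan's theorem~\cite{Lachlan}, it also covers all stable homogeneous structures in finite relational languages of any arity, since these are interpretable in $(\Q;<)$.

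We do not settle the conjecture for Ramsey structures of arbitrary arity, nor for all binary structures. It is asked in~\cite[Question~1]{BHK} whether every binary homogeneous structure has a Ramsey expansion. A positive answer, even in its weak $\omega$-categorical form, would make the last hypothesis of Theorem~\ref{thm:main} redundant.

As in~\cite{BPSS}, we separate the action of a group on an underlying geometry from a compact kernel. After the preliminaries (Section~\ref{sec:prelim}), we show in Section~\ref{sec:geometry} that the geometry of every reduct is distributive. This is related to Thomas' theorem on binary pseudoplanes~\cite{Thomas98} and to Koponen's work on binary simple structures~\cite{Koponen}. The main new step is in Section~\ref{sec:sequences}. Reducts need not be binary, but we show that whether a sequence is indiscernible over a tuple does not depend on the relations between independent parts of the tuple. Section~\ref{sec:covers} treats the compact kernels. It combines canonization in the sense of~\cite{BP,BPT} with repeated differences, a device familiar from permutation modules; see for instance~\cite{YBK}. An induction in Section~\ref{sec:induction} completes the proof.

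\section{Preliminaries}\label{sec:prelim}

\subsection{Structures and groups}

\begin{definition}
A countably infinite structure $\M$ with domain $M$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item $\M$ is homogeneous in a finite language of unary and binary relations.
\item There is $b_0\geq 3$ such that a finite structure embeds into $\M$ whenever all its substructures of size at most $b_0$ do.
\item $\Aut(\M)$ has a closed oligomorphic subgroup which is extremely amenable, that is, which has a fixed point in every continuous action on a non-empty compact space.
\end{enumerate}
\end{definition}

By~\cite{KPT}, these are the infinite structures of Theorem~\ref{thm:main}.

\begin{center}\fbox{\begin{minipage}{.9\linewidth}
Throughout, $\M$ is admissible, $G=\Aut(\M)$, and $G^*\leq G$ is as in~(3). The letters $H,H',J$ denote closed subgroups of $\Sym(M)$ containing $G$.
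\end{minipage}}\end{center}

Groups act on the left, and $H_A$ is the pointwise stabilizer of $A$. For finite $P\subseteq M$, the group $G^*_P$ is again extremely amenable~\cite{BPT}. Tuples are finite, and juxtaposition denotes concatenation or union. Elements of $M$ are called \emph{points}.

The \emph{$H$-type} of a tuple or sequence is its type in the reduct corresponding to $H$, and \emph{$H$-indiscernible} is understood in the same way. Tuples have the same $H$-type if and only if they are \emph{conjugate}, that is, lie in one $H$-orbit. Infinite configurations may be taken in a saturated elementary extension. The $G$-type of a configuration is determined by the $G$-types of its pairs of points.

\subsection{Imaginaries}

An \emph{$H$-imaginary} is an imaginary element of the reduct corresponding to $H$. Equivalently, it is an element of an $H$-set whose stabilizer is open. If $H\leq J$, then every $J$-imaginary is an $H$-imaginary. For a finite set $A$ of imaginaries, $\acl_H(A)$ consists of the imaginaries with finite $H_A$-orbit. We omit $H$ when it is clear. Note that $G^*_P$ fixes $\acl_G(P)$ pointwise.

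We call $a$ and $a'$ \emph{twins over $A$} if they are terms of one infinite sequence indiscernible over $A$. We use three standard facts about $\omega$-categorical structures.
\begin{itemize}
\item An imaginary fixed by $H_{\acl(A)}$ lies in $\acl(A)$.
\item A sequence indiscernible over $A$ is indiscernible over $\acl(A)$.
\item Two imaginaries have the same type over $\acl(A)$, written $a\equiv_{\acl(A)}a'$, if and only if they are joined by a finite chain of twins over $A$. This relation has finitely many classes on each orbit.
\end{itemize}

\begin{lemma}\label{lem:moves}
Let $R,R_1,\dots,R_m$ be finite sets of imaginaries with $\acl(R)=\bigcap_l\acl(R_l)$, and let $a$ be an imaginary. Every $h\in H_{\acl(R)}$ agrees on $a$ with a finite product of elements of the groups $H_{\acl(R_l)}$.
\end{lemma}
\begin{proof}
Let $V$ be generated by these groups. The open subgroup $U=H_{aR_1\dots R_m}$ normalizes $V$. Hence $VU$ is an open subgroup, and so is the stabilizer of an imaginary. This imaginary lies in every $\acl(R_l)$, hence in $\acl(R)$. Thus $h\in VU$.
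\end{proof}

If the $R_l$ are parts of a tuple $a$, the partial products give a path from $a$ to $ha$. Each step preserves the type over the algebraic closure of one of the corresponding parts of the current tuple.

\subsection{Rank}

We use the rank of~\cite[Section~2.2]{CH}; see also~\cite[Section~2]{Simon}. Here $\rk(a/A)\geq n+1$ if there are a finite $B\supseteq A$ and $c\in\acl(Ba)\setminus\acl(B)$ with $\rk(a/Bc)\geq n$. When ranks are finite,
\[
\rk(ab/A)=\rk(a/Ab)+\rk(b/A).
\]
We say that $a$ and $b$ are \emph{independent over $A$} if $\rk(a/Ab)=\rk(a/A)$. Independence is then symmetric and transitive, and $a$ has a conjugate over $A$ independent from any given finite set. Binary homogeneous structures have finite rank~\cite[Section~7]{Simon}. We let $\rho$ be the largest $G$-rank of a point. By the next lemma, all $H$-ranks are finite as well.

\begin{lemma}\label{lem:rank}
If $H\leq J$, then $\rk_J(a/A)\leq\max\{\rk_H(a'/A):a'\in J_Aa\}$.
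\end{lemma}
\begin{proof}
We use induction. Let $B,c$ witness $\rk_J(a/A)\geq n+1$. The infinite set $J_Bc$ is a finite union of $H_B$-orbits, so after applying an element of $J_B$ we have $c\notin\acl_H(B)$. Some $a'\in J_{Bc}a$ satisfies $\rk_H(a'/Bc)\geq n$. Since $c\in\acl_H(Ba')$, we get $\rk_H(a'/A)\geq n+1$.
\end{proof}

\section{The geometry of a closed supergroup}\label{sec:geometry}

In this section, all notions refer to a fixed $H$ unless indicated otherwise.

\subsection{Distributivity}

\begin{lemma}\label{lem:growth}
For every orbit $O$ of imaginaries there is $d$ such that $|O\cap\acl(S)|=O(|S|^d)$ for non-empty finite $S\subseteq M$.
\end{lemma}
\begin{proof}
It suffices to treat $H=G$. Represent $c\in O$ by a tuple $\bar c$ of points. Then $c\notin\acl(S)$ if and only if $\bar c$ begins an $S$-indiscernible sequence whose terms represent distinct imaginaries. There are finitely many types of such sequences over $\emptyset$, say $k$. For each of them, the required structure on $S$ together with the sequence is completely determined. If it does not exist, then it already fails to exist for a subset of $S$ of size at most $b_0$. So every element of $O\cap\acl(S)$ is algebraic over at most $d=kb_0$ points of $S$.
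\end{proof}

\begin{lemma}\label{lem:trivial}
Imaginaries which are pairwise independent over a finite set are independent over it.
\end{lemma}
\begin{proof}
By induction, it suffices to treat triples over all finite sets. Let $a,b,c$ be a counterexample over $A$ with $\rk(a/A)+\rk(b/A)$ minimal. By the definition of rank and additivity, there are $B\supseteq A$ independent from $a$ over $A$, and $z\in\acl(Ba)$ with $\rk(z/B)=1$. Choose $B$ independent from $abc$ over $A$. If $z\notin\acl(Bbc)$, then $a,b,c$ is a smaller counterexample over $Bz$. So $z,b,c$ is a counterexample over $B$, and minimality gives $\rk(a/A)=1$. Likewise $\rk(b/A)=1$. Thus $a$ and $b$ are interalgebraic over $Ac$.

Work over $A$. Choose $a_0,c_1,a_1,\dots,c_n,a_n$ such that $(a_{i-1},a_i,c_i)$ is alternately conjugate to $(a,b,c)$ and to $(b,a,c)$, and such that $c_ia_i$ is independent from the earlier terms over $a_{i-1}$. Each of $c_i$ and $a_i$ is then independent from $a_0c_1\dots a_{i-1}$. So $a_0,c_1,\dots,c_n$ are independent and $a_n$ is algebraic over them. Moreover, $a_n$ is not algebraic over $a_0(c_j)_{j\neq i}$. Indeed $a_i$ is not, and $a_n$ is interalgebraic with $a_i$ over $c_{i+1}\dots c_n$.

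Successively replace each $c_i$ by $t$ independent conjugates over $a_0$ and all the other current $c$'s. We obtain an independent family of $nt$ imaginaries whose $t^n$ transversals are all conjugate to $c_1\dots c_n$ over $a_0$. Each transversal gives a copy of $a_n$. These copies are distinct, by independence and the previous paragraph. For large $n$ and $t\to\infty$, this contradicts Lemma~\ref{lem:growth}.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $v$ and $B\supseteq A$ be independent over $A$, and let $z\in\acl(Bv)$ have rank one over $B$. Then some $z^*\in\acl(Av)$ is interalgebraic with $z$ over $B$.
\end{lemma}
\begin{proof}
Work over $A$ and put $n=\rk(v)$. Let $v'$ be a conjugate of $v$ over $Bz$, independent from $v$ over $Bz$. Then $\rk(vv'/B)=2n-1$. By Lemma~\ref{lem:trivial}, $v$ and $v'$ are dependent. Hence $\rk(vv')=2n-1$, and $vv'$ is independent from $B$.

Let $p=(u,u')$ be a conjugate of $(v,v')$. Call a finite set $C$ a \emph{witness} for $p$ if $C$ is independent from $p$ and there is
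\[
z_C(p)\in(\acl(Cu)\cap\acl(Cu'))\setminus\acl(C).
\]
The intersection has rank one over $C$, so $z_C(p)$ is unique up to interalgebraicity over $C$. Any $C'\supseteq C$ independent from $p$ is a witness too, and we may take $z_{C'}(p)=z_C(p)$. By extension, finitely many pairs have a common witness independent from their union.

Put $p\approx p'$ if $z_C(p)$ and $z_C(p')$ are interalgebraic over a common witness $C$ independent from $pp'$. This does not depend on $C$: two choices $C,C'$ can be made independent over $pp'$, and then both give the same answer as $CC'$. So $\approx$ is an invariant equivalence relation. Let $z^*$ be the class of $(v,v')$.

Pairwise inequivalent pairs with first entry $v$ give pairwise independent elements of rank one in $\acl(Cv)$, for a suitable $C$. By Lemma~\ref{lem:trivial} there are at most $n$ of them. Thus $z^*\in\acl(v)$, and similarly $z^*\in\acl(v')$. Independent pairs are inequivalent, so $z^*\notin\acl(\emptyset)$, and hence $z^*\notin\acl(B)$. Both $z^*$ and $z$ are therefore choices of $z_B(v,v')$.
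\end{proof}

\begin{proposition}\label{prop:distributive}
The sets $\acl(A)$, for finite $A$, form a distributive lattice. Its intervals are finite, and the rank increases by one along every covering pair.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:descent} and the definition of rank, if $a\notin\acl(A)$ then $\acl(Aa)$ contains an element of rank one over $A$. So we can reach $\acl(Aa)$ by a chain $A_0=A$, $A_{i+1}=A_ia_i$ with $\rk(a_i/A_i)=1$.

Suppose that $a$ and $b$ are dependent over $A$. For some $i$, the element $b$ is independent from $A_i$ over $A$ and $a_i\in\acl(A_ib)$. Lemma~\ref{lem:descent} gives $z^*\in\acl(Ab)$ interalgebraic with $a_i$ over $A_i$. Then $z^*\in\acl(Aa)\setminus\acl(A)$.

It follows that two members of the lattice are independent over their intersection. So the lattice is modular. It contains no diamond by Lemma~\ref{lem:trivial}, and is therefore distributive. Finally, distributive lattices of finite height are finite.
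\end{proof}

\subsection{Coordinates}

A \emph{coordinate} of $H$ is a join-irreducible member of this lattice, regarded as an imaginary. Let $\Z$ be the poset of coordinates, and write $\dn z=\{z':z'\leq z\}$. The \emph{support} $\supp(A)$ is the finite down-set of coordinates contained in $\acl(A)$. Proposition~\ref{prop:distributive}, extension and Ramsey's theorem give the following.

\begin{enumerate}
\item[(C1)] $\supp(AB)=\supp(A)\cup\supp(B)$, and $\rk(a/A)=|\supp(a)\setminus\supp(A)|$.
\item[(C2)] For all $a,A,B$ there is $h\in H_{\acl(A)}$ with $\supp(ha)\cap\supp(B)\subseteq\supp(A)$.
\item[(C3)] The supports of any two terms of an indiscernible sequence meet in the same set, its \emph{kernel}, and the sequence is indiscernible over its kernel. If $e$ is a down-set with $\supp(a)\cap\supp(B)\subseteq e\subseteq\supp(a)$, then $a$ begins a $B$-indiscernible sequence with kernel $e$.
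\end{enumerate}

For a coordinate $z$, the set $M_z=\{a\in M:z\in\supp(a)\}$ is non-empty. By (C2), there are points $a,a'$ with $\supp(a)\cap\supp(a')=\dn z$. We say that such a pair \emph{marks} $z$. In particular, $z\leq z'$ if and only if $M_z\supseteq M_{z'}$.

We identify $z$ with $M_z$, so that it makes sense for two groups to have the same coordinates. For $a\in M_z$, the set $M_z$ is $G^*_a$-invariant. Hence \emph{only finitely many families $\Z$ occur as $H$ varies}.

The \emph{weight} of an $H$-imaginary $u$ is $\wt(u)=\max_{h\in H}\rk_G(hu)$. If $u\in\acl(u')$, then $\wt(u)\leq\wt(u')$. If moreover $u'\notin\acl(u)$, the inequality is strict: choose $u$ of maximal $G$-rank in its orbit, and move $u'$ out of $\acl_G(u)$ by an element of $H_u$. We put
\[
\Z_r=\{z\in\Z:\wt(z)\leq r\}.
\]
These are invariant down-sets, $\Z_0=\emptyset$, and $\Z_\rho=\Z$.

\begin{lemma}\label{lem:grid}
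Let $T\subseteq\Z$ be a finite down-set and $n\geq1$. There are $h_t\in H$, for $t\in\{1,\dots,n\}^T$, with the following properties.
\begin{enumerate}
\item For $z,z'\in T$, we have $h_tz=h_{t'}z'$ if and only if $z=z'$ and $t,t'$ agree on $\dn z$.
\item For $a\in\acl(T)$, the element $h_ta$ depends only on $t|_{\supp(a)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the identity and introduce the indices one at a time, larger coordinates first. When we reach $z$, all maps constructed so far fix $z$. Let $C$ be the union of the images of $T$ under these maps, and let $C_0=\{z'\in C:z'\not\geq z\}$. By (C2), choose $g_1,\dots,g_n\in H_{\acl(C_0)}$ such that the sets $g_iC$ meet pairwise in $C_0$. Replace each $h_t$ by the $n$ maps $g_ih_t$. Both properties, restricted to the indices introduced so far, are preserved.
\end{proof}

We shall also compare coordinates in different structures.

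\begin{lemma}\label{lem:pullback}
Let $H_1,H_2$ be closed supergroups of the automorphism groups of admissible structures $\M_1,\M_2$. Let $\pi\colon M_1\to M_2$ send $H_1$-conjugate tuples to $H_2$-conjugate tuples. For a coordinate $z$ of $H_2$, put $\hat z=\{a\in M_1:z\in\supp(\pi a)\}$.
\begin{enumerate}
\item If $a\in\hat z$, then $\hat z$ is an $H_1$-imaginary in $\acl(a)$. Its conjugates have the form $\hat z'$ with $z'\in H_2z$.
\item Let $(a_i)$ be an indiscernible sequence of tuples in $M_1$, and let $z\in\supp(\pi a_0)$. Then $z$ lies in the kernel of $(\pi a_i)$ if and only if $\supp(\hat z)$ is contained in the kernel of $(a_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h\in H_1$. On each finite set containing $a$, we have $\pi h=h_2\pi$ for some $h_2\in H_2$. The coordinate $z'=h_2z$ lies in the finite set $\supp(\pi ha)$, so one $z'$ works for all finite sets. Then $h\hat z=\hat z'$. This proves~(1).

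For~(2), if $a_1$ meets $\hat z$, then $\hat z\in\acl(a_0)\cap\acl(a_1)$. Conversely, if $\hat z$ is algebraic over the kernel, the sequence is indiscernible over $\hat z$, and so every term meets $\hat z$.
\end{proof}

\section{Indiscernible sequences in a reduct}\label{sec:sequences}

\subsection{Naming a sequence}\label{sec:naming}

An \emph{$m$-block sequence} is a sequence $X=X_1+\dots+X_m$ of pairwise disjoint ordered pairs of points such that each block $X_i$ is indexed by $\Q$, and the $G$-type of two terms in increasing order depends only on their blocks. We use pairs so that terms can mark coordinates.

Place $b_0$ terms of each block in $M$, and call this finite subsequence $X^{\rm f}$. Let $M^X$ be the set of $u\in M$ for which the $G$-type of $(x,u)$, for $x\in X^{\rm f}$, depends only on the block of $x$. This type is the \emph{colour} of $u$ on that block. By finite boundedness, we may choose the rest of $X$, in an elementary extension, so that every $u\in M^X$ has the same colours on the entire blocks.

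Let $\M^X$ be the structure induced on $M^X$, with unary predicates for the colours. Its finite substructures are exactly the finite structures with prescribed colours which can be realized over $X$. It is admissible: conditions (1) and (2) are inherited from $\M$, and the closure of the image of $G^*_{X^{\rm f}}$ witnesses~(3). Its imaginaries and algebraic closure are computed in $\M$ over $X^{\rm f}$. Since rank is the length of a longest chain of closed sets, ranks in $\M^X$ are at most the corresponding ranks in $\M$ over $X^{\rm f}$. In particular, points have rank at most $\rho$, whatever $m$ is.

\begin{lemma}\label{lem:backforth}
Let $X,X'$ be $m$-block sequences, and let $\bar a$ in $M^X$ and $\bar b$ in $M^{X'}$ be such that $X\bar a$ and $X'\bar b$ have the same $H$-type. For every $c\in M^X$ there is $d\in M^{X'}$ such that $X\bar ac$ and $X'\bar bd$ have the same $H$-type.
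\end{lemma}
\begin{proof}
Find such a $d$ in a saturated extension. Shrink each block of $X'$ to a copy of $\Q$ on which $d$ has constant colour. This changes neither the $G$-type of $X'\bar b$ nor the $H$-type of $X'\bar bd$. Now realize the resulting structure on $\bar bd$ in $\M^{X'}$.
\end{proof}

Taking $X'=X$, we see that the $H$-types over $X$ of tuples in $M^X$ are the orbits of a closed group $H^X\geq\Aut(\M^X)$. Section~\ref{sec:geometry} applies to this group.

\begin{definition}
Let $X$ be an $H$-indiscernible $2$-block sequence. A tuple in $M^X$ is \emph{valid} if $X$ is $H$-indiscernible over it. A set of coordinates of $H^X$ is \emph{valid} if it is contained in the support of a valid tuple.
\end{definition}

For the rest of this section, $X=X^-+X^+$ is a $G$-indiscernible $2$-block sequence. Supports, algebraic closure, independence and conjugacy refer to $H^X$. We write $\sim$ for conjugacy.

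\subsection{Flat tuples}

A tuple in $M^X$ is \emph{flat} if each of its points has the same colour on both blocks. Flat tuples are valid, and a union of flat tuples is flat.

Each of $X^-$ and $X^+$ has the same $G$-type as $X$. So every tuple or sequence in $M^X$ has a \emph{left flattening} and a \emph{right flattening}. These have the same $G$-type as the original, and each point has on both blocks its original colour on $X^-$, respectively on $X^+$. A flattening can be chosen to fix any given flat subtuple. Conjugate tuples have conjugate left flattenings and conjugate right flattenings. A valid tuple is conjugate to its flattenings.

Cutting $X$ into $m$ blocks instead of two gives a structure $\M^{(m)}$ and a group $H^{(m)}$. There are maps $\pi_j,\varphi_j\colon M^{(m)}\to M^X$ preserving $G$-types such that $\pi_ju$ has the colours of $u$ on $X_j$ and $X_{j+1}$, while $\varphi_ju$ is flat with the colour of $u$ on $X_j$. Lemma~\ref{lem:pullback} applies to these maps. A configuration in $M^X$ can be \emph{copied at gap $j$} into $M^{(m)}$, by using its left colours on $X_1,\dots,X_j$ and its right colours on the remaining blocks. Copying preserves indiscernibility.

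\begin{lemma}\label{lem:kernel}
An indiscernible sequence $\Sigma$ of tuples in $M^X$ whose first term $c$ is flat has a left and a right flattening which begin with $c$ and have the same kernel as $\Sigma$.
\end{lemma}
\begin{proof}
Identify $c$ with a copy in $M^{(m)}$, and choose the $\pi_j$ with $\pi_jc=c$. For $z\in\supp(c)$, let $\hat z_j$ be its pullback along $\pi_j$. The supports of $c$ for $H^X$ and for $H^{(m)}$ both have size at most $\rho|c|$. So for large $m$ there are $j<k$ with $\supp(\hat z_j)=\supp(\hat z_k)$ for all $z$.

Let $\Sigma_i$ be a copy of $\Sigma$ at gap $i$ beginning with $c$. By Lemma~\ref{lem:pullback}(2), $\pi_j\Sigma_i$ and $\pi_k\Sigma_i$ have the same kernel. For $i=j$ they are a copy of $\Sigma$ and a right flattening. For $i=k$ they are a left flattening and a copy of $\Sigma$. In either case, apply an automorphism of $\M^X$ sending the first two terms of the copy to those of $\Sigma$.
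\end{proof}

Applying this to a sequence from (C3) and choosing a suitable term gives the following.

\begin{corollary}\label{cor:flat}
Let $c$ be flat, $e\subseteq\supp(c)$ a down-set, and $Z$ a finite set of coordinates. There is a flat $c'\equiv_{\acl(e)}c$ with $\supp(c')\cap Z\subseteq e$.
\end{corollary}

\subsection{Moving a point in a valid tuple}

Our goal is the following statement. Note that $v$ and $v'$ may have different types over $Bw$.

\begin{proposition}\label{prop:gluing}
Let $B,w$ be tuples and $v,v'$ points in $M^X$. Suppose that
\[
v\equiv_{\acl(B)}v'\qquad\text{and}\qquad\supp(vv')\cap\supp(w)\subseteq\supp(B).
\]
If $Bwv$ is valid, then so is $Bwv'$.
\end{proposition}

The proof is by induction on a number which measures how many colours of $v$ remain invisible to $H$ over $B$. Fix a term $x_0$ of $X$.

\begin{definition}
Let $B$ be flat and $Bv$ valid. Let $\Col(B,v)$ be the set of $G$-types of $(x,v)$, where $x$ ranges over the pairs having the same $G$-type as $x_0$ over $B$ and the same $H$-type as $x_0$ over $Bv$. For an arbitrary valid $Bv$, put
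\[
\kappa(B,v)=\min_{\substack{B^*\sim B\\ B^*\text{ flat}}}\ \ \max_{v^*:\ B^*v^*\sim Bv}|\Col(B^*,v^*)|.
\]
\end{definition}

This number depends only on the conjugacy class of $Bv$. From a failure of Proposition~\ref{prop:gluing}, we shall construct a tuple in which every point has a smaller value of $\kappa$ over the others. In the next two lemmas we assume that
\begin{equation}\label{eq:bad}
Bw\text{ is flat},\quad Bv\text{ is valid},\quad Bwv\text{ is not valid},\quad \supp(v)\cap\supp(w)\subseteq\supp(B).
\end{equation}

\begin{lemma}\label{lem:array}
There are disjoint dense sets $I,I'\subseteq\Q$, pairs $(x_i)_{i\in I}$ and points $(v_j)_{j\in I'}$ with the following properties.
\begin{enumerate}
\item The $G$-type over $Bw$ of a finite part of this array depends only on its order pattern, and $(x_i)$ has the $G$-type of $X$ over $Bw$.
\item For each $j$, the configuration $(x_i)_{i<j},(x_i)_{i>j},v_j$ has the $H$-type of $X^-,X^+,v$ over $Bw$.
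\item Let $j\neq k$, and identify with $X$ the $x_i$ in an open interval avoiding $j$ and $k$. Then $v_j$ and $v_k$, viewed as flat points of $M^X$, are independent over $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $Bw$ with a copy in $M^{(m)}$, and choose the $\varphi_i$ to fix it. For each $j<m$, copy $v$ at gap $j$ over $Bw$. Using (C2) for $H^{(m)}$, replace these copies by conjugates $v_j$ over $Bw$ which are independent over $Bw$.

We claim that $\varphi_iv_j$ and $\varphi_iv_k$ are independent over $B$ for $j\neq k$. Let $z$ lie in both supports. Its pullback $\hat z$ along $\varphi_i$ lies in $\acl(v_j)\cap\acl(v_k)\subseteq\acl(Bw)$, computed for $H^{(m)}$. By (C3), $Bv$ begins a $Bw$-indiscernible sequence $\Sigma$ in $M^X$ with kernel $\supp(B)$. Since $Bv$ is conjugate to a flat tuple, Lemma~\ref{lem:kernel} shows that the flattenings of $\Sigma$ over $B$ also have kernel $\supp(B)$. Copy $\Sigma$ at gap $j$ and conjugate it over $Bw$ so that it begins with $Bv_j$. It is indiscernible over $\hat z$, so $z$ lies in the kernel of its image under $\varphi_i$. This image has the type of a flattening of $\Sigma$. Thus $z\in\supp(B)$, as claimed.

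Now let $m$ grow. Ramsey's theorem and compactness give an array as in~(1), and (2) and (3) are inherited.
\end{proof}

\begin{lemma}\label{lem:tuple}
There is a flat tuple $BPA$, where $A=(v_1,\dots,v_n)$ and $n\geq2$, such that:
\begin{enumerate}
\item the $v_l$ are independent over $B$, and $Bv_l\sim Bv$;
\item $P$ consists of finite sequences $P^-,P^+$ of pairs such that $P^-+X+P^+$ is $H$-indiscernible over each $Bv_l$;
\item $\kappa(B_l,v_l)<\kappa(B,v)$ for every $l$, where $B_l=BP(v_k)_{k\neq l}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the array of Lemma~\ref{lem:array}. For a word $W$ in the letters $\mathsf x,\mathsf v$, let $[W]$ be the $H$-type over $B$ of a part of the array with order pattern $W$. Here we always list first the $x_i$ and then the $v_j$, each in increasing order.

\textbf{Claim:} $[W]$ is not determined by the numbers of occurrences of the two letters.

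Otherwise the array has the same $H$-type over $B$ as an array $(x_i^*),(v_j^*)$ whose finite parts have the $G$-types of the patterns $\mathsf x\cdots\mathsf x\mathsf v\cdots\mathsf v$. Let $w^*$ correspond to $w$. Some set of indices $i$ on which the $G$-type of $x_i^*w^*$ is constant is dense in an interval. Choose $j$ inside this interval. As the language is binary, these $x_i^*$ form a $G$-indiscernible sequence over $Bw^*v_j^*$. This contradicts Lemma~\ref{lem:array}(2), since $Bwv$ is not valid, and proves the claim.

\medskip
It follows that there are $a,j\geq0$ and a word $U$ with
\begin{equation}\label{eq:read}
[\mathsf x^{a}\,\mathsf x\,\mathsf v^j\,U]\neq[\mathsf x^a\,\mathsf v^j\,\mathsf x\,U].
\end{equation}
Indeed, otherwise we could exchange the first two maximal runs of any word without changing its type. Repeating this sorts the word, contrary to the claim. Choose such data with $j$ minimal; clearly $j\geq1$. Choose data for the mirror image of~\eqref{eq:read} in the same way.

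Identify an open interval of the $x_i$ with $X$. Choose finitely many pairs $P$ and points $A$ from the array, on both sides of this interval. The left part should begin with $\mathsf x^{a+1}$ and contain at least $j$ letters $\mathsf v$, and the right part should contain $U$ as a subsequence. We also require the mirror conditions. Then (1) and (2) hold by Lemmas~\ref{lem:array} and~\ref{lem:trivial}.

For (3), we may assume by symmetry that $v_l$ is on the left. Let $x_*$ be the $(a+1)$-st pair on the left. Let $V\subseteq B_l$ consist of $B$, the first $a$ pairs, $j-1$ left points other than $v_l$, and a copy of $U$ on the right. By the minimality of $j$, the sequence $x_*+X$ is $H$-indiscernible over $V$. By~\eqref{eq:read}, $x_*$ and $x_0$ have different $H$-types over $Vv_l$. By~(2), they have the same $H$-type over $Bv_l$.

Let $B^*$ attain the minimum in $\kappa(B,v)$, and extend it to a conjugate $V'$ of $V$. The block $X^-$ is $G$-indiscernible over $V'$. Use one term of $X^-$ in the role of $x_*$, and the terms after it in the role of $X$. Since $x_*+X$ is $H$-indiscernible over $V$, this gives a flat tuple $V^*x^*\sim Vx_*$ extending $B^*$, in which $x^*$ has the same $G$-type over $V^*$ as $x_0$. Extend it to a conjugate of $B_l$ and flatten. As $B_l$ is valid, we obtain a flat $B_l^*\sim B_l$ extending $V^*x^*$.

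Let $B_l^*v^*\sim B_lv_l$. Clearly $\Col(B_l^*,v^*)\subseteq\Col(B^*,v^*)$, and the $G$-type of $(x^*,v^*)$ lies in the larger set. Suppose that it lies in the smaller one, as witnessed by $x$. Then $x$ and $x^*$ have the same $G$-type over $V^*$ and over $v^*$, hence over $V^*v^*$. But $x$ has the $H$-type of $x_0$ over $V^*v^*$, and $x^*$ does not. So the inclusion is proper for every $v^*$, which proves~(3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gluing}]
We use induction on $\kappa(B,v)=\kappa(B,v')$. By conjugating, we may assume that $Bwv$ is flat. Suppose that $Bwv'$ is not valid. Then~\eqref{eq:bad} holds for $v'$, and Lemma~\ref{lem:tuple} gives a tuple $BP_0A_0$.

Join $v$ to $v'$ by a chain of twins over $B$. Choose flat pairs $P$, as many on each side as in $P_0$, which continue $X$ to a $G$-indiscernible sequence. Give every point of $Bw$ and of the chain its left colour on $P^-$ and its right colour on $P^+$. This configuration is realized by shortening $X$ at both ends. In particular, $BPwv$ is flat, $BPv$ is conjugate to $BP_0v_1$, and the twins remain twins over $BP$. Thus $v\equiv_{\acl(BP)}v'$.

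Extend $v$ to a tuple $A$ with $BPA\sim BP_0A_0$. By flattening and Corollary~\ref{cor:flat}, we may assume that $A$ is flat and $\supp(A)\cap\supp(w)\subseteq\supp(BP)$. Then $BPwA$ is valid. By (C2), there is $A'\equiv_{\acl(BP)}A$ with first entry $v'$ and $\supp(A')\cap\supp(w)\subseteq\supp(BP)$.

By Lemma~\ref{lem:tuple}(1), the supports of the tuples $B_l$ intersect in $\supp(BP)$. So Lemma~\ref{lem:moves} gives a path from $A$ to $A'$ in which each step changes one entry and preserves its type over the algebraic closure of $BP$ and the other entries. Conjugate the path over $BPAA'$ so that its support meets $\supp(w)$ only inside $\supp(BP)$. By Lemma~\ref{lem:tuple}(3), the induction hypothesis applies to every step. So $BPwA'$ is valid, a contradiction.
\end{proof}

\begin{corollary}\label{cor:gluing}
Let $u$ be a finite down-set of coordinates, and let $z,z'\notin u$. Suppose that $e=\dn z\setminus\{z\}$ is contained in $u$ and that $z\equiv_{\acl(e)}z'$. If $u\cup\{z\}$ is valid, then so is $u\cup\{z'\}$.
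\end{corollary}
\begin{proof}
We may assume that $u\cup\{z\}$ lies in the support of a flat tuple. Apply Corollary~\ref{cor:flat} with the down-sets $u$, $\dn z$ and $e$ in turn. We obtain a flat tuple $w$ whose support contains $u$ and avoids $z,z'$, and flat points $v,b$ with
\[
z\in\supp(v),\qquad \supp(v)\cap\supp(w)=e,\qquad \supp(b)\cap\supp(wv)=e.
\]
Choose $b'v'\equiv_{\acl(e)}bv$ with $z'\in\supp(v')$ and $\supp(b'v')\cap\supp(w)=e$. By Lemma~\ref{lem:moves}, there is a path from $bv$ to $b'v'$ in which each step moves one of the two points over the algebraic closure of the other. By (C2), we may assume that its support meets $\supp(w)$ in $e$. Proposition~\ref{prop:gluing} applies to every step, with the unmoved point as $B$. So $wb'v'$ is valid.
\end{proof}

\section{The compact kernels}\label{sec:covers}

A \emph{chart} is a structure with domain $M$ which embeds into $\M$. It assigns a $G$-type to every tuple of points. The charts form a compact space on which $G$ acts continuously. Two charts are \emph{$H$-equivalent} if they assign to every tuple $G$-types which belong to the same $H$-type. This is a closed equivalence relation. For finite $P\subseteq M$, only finitely many charts are $G^*_P$-invariant.

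\begin{definition}
Let $r\geq0$. The groups $H$ and $H'$ are \emph{$r$-similar} if:
\begin{enumerate}
\item they have the same coordinates and the same orbits on pairs of coordinates, and hence the same sets $\Z_i$;
\item they have the same orbits on tuples from $\Z_r$;
\item for every $P\subseteq M$ with $|P|\leq2\rho$, the relations of $H$-equivalence and $H'$-equivalence coincide on the $G^*_P$-invariant charts.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:covers}
Let $H,H'$ be $r$-similar, and let $J$ be the closed group they generate. Let $e$ be a tuple from $\Z_r$ and $u\in\acl_J(e)$. Then $(e,u)$ has the same orbit under $H$ and under $H'$.
\end{proposition}
\begin{proof}
Let $E$ be the countable set of all such pairs $(e,u)$. Let $L$ be the set of maps $E\to E$ which preserve first entries and agree on every finite set with an element of $J$. Each orbit $J_eu$ is finite, so $L$ is a compact group. The group $G$ acts on it continuously by $\ell^g=g^{-1}\ell g$.

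Let $L_H$ be the subgroup of those $\ell$ with $\ell p\in Hp$ for all $p\in E$. Let $L_n$ consist of those $\ell$ which agree on every finite set with an element of the product set $(HH')^n$. The sets $L_n$ are compact and $G$-invariant, and $L_n^{-1}L_n\subseteq L_{2n+1}$.

It suffices to prove that $L_n\subseteq L_H$ for all $n$. Indeed, given $h'\in H'$, there are $h_i\in H$ such that the $h_ih'$ fix larger and larger finite parts of $\Z_r$. A subsequence converges on $E$ to an element of $L_1$. If this lies in $L_H$, then $h'p\in Hp$ for all $p$. The reverse inclusion of orbits follows by symmetry.

\medskip
\textbf{Claim 1:} If $|P|\leq2\rho$ and $\ell\in L_n$ is fixed by $G^*_P$, then $\ell\in L_H$.

To a product $h_{2n}\cdots h_1$ with factors alternately in $H$ and $H'$, associate the charts $y_0,\dots,y_{2n}$, where $y_i$ assigns to $\bar a$ the $G$-type of $h_i\cdots h_1\bar a$. Consider the limits of these sequences of charts along products converging to $\ell$. They form a non-empty compact set. It is $G^*_P$-invariant, because conjugation by an element of $G$ can be absorbed into the first and last factors. Take a fixed point $(y_0,\dots,y_{2n})$.

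Consecutive charts are $H$-equivalent or $H'$-equivalent. By similarity, they are all $H$-equivalent to $y_0=\M$. Given $p\in E$, choose a tuple $\bar a$ of points with $J_{\bar a}\leq J_p$. There is a product $h$ such that $hp=\ell p$ and $h\bar a$ has the $G$-type which $y_{2n}$ assigns to $\bar a$. Then $h\bar a\in H\bar a$, and so $\ell p\in Hp$. This proves Claim~1.

\medskip
Let $D$ be a finite set of coordinates of $G$. Say that $\ell$ is \emph{concentrated at $D$} if it fixes every $(e,u)$ with $D\not\subseteq\supp_G(e)$. Every element of $L$ is concentrated at $\emptyset$.

\medskip
\textbf{Claim 2:} If $|D|\leq2\rho$ and $\ell\in L_n\setminus L_H$ is concentrated at $D$, then some element of $L_{2n+1}\setminus L_H$ is concentrated at $D\cup\{z\}$ for some $z\notin D$.

Choose $p$ with $\ell p\notin Hp$, and let $F$ be the finite set $Lp$. Let $\Gamma$ be the group induced by $L_H$ on $F$, so that $\ell|_F\notin\Gamma$. Choose $P$ with $|P|\leq2\rho$ and $D\subseteq\supp_G(P)$. The closure of the $G^*_P$-orbit of $\ell$ contains a fixed point, which lies in $L_H$ by Claim~1. So there is $g\in G^*_P\leq G_{\acl_G(D)}$ with $\ell^g|_F\in\Gamma$.

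Let $W\supseteq F$ be finite and $L$-invariant, and put $T=\supp_G(WD)$. We have $T\neq\supp_G(D)$, since $g$ does not fix $F$ pointwise. For $z\in T\setminus\supp_G(D)$, put $T_z=\{z'\in T:z'\not\geq z\}$. These down-sets intersect in $\supp_G(D)$. By Lemma~\ref{lem:moves}, $g$ agrees on $W$ with a product $k_1\cdots k_s$, where $k_i\in G$ fixes $\acl_G(T_{z_i})$ pointwise.

Put $\ell_i=\ell^{k_1\cdots k_i}$. All $\ell_i$ are concentrated at $D$. Moreover, $\ell_{i-1}$ and $\ell_i$ agree on every $(e,u)\in W$ with $z_i\notin\supp_G(e)$, because $k_i$ fixes all pairs with this first entry. As $\ell_0|_F\notin\Gamma$ and $\ell_s|_F\in\Gamma$, some $q=\ell_{i-1}^{-1}\ell_i$ has $q|_F\notin\Gamma$. In particular $z_i\in\supp_G(F)$.

Let $W$ exhaust $E$, and pass to a subsequence on which $z_i$ and $q|_F$ are constant. A limit point of the elements $q$ proves Claim~2.

\medskip
Suppose now that some $L_n$ is not contained in $L_H$. By Claim~2, there is a non-trivial $\ell\in L$ concentrated at a set $D$ of size $2\rho+1$. Let $\ell$ move $p=(e,u)$, and choose a tuple $\bar a$ of points with $J_{\bar a}\leq J_p$. Apply Lemma~\ref{lem:grid} to $G$ and $\supp_G(\bar a)\supseteq D$, with $m$ values for each index. Keep the $m^{2\rho+1}$ maps $g_t$ for which $t$ equals $1$ outside $D$.

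The set $C=\bigcup_tg_t\bar a$ has at most $|\bar a|m^\rho$ points. The element $g_t\ell g_t^{-1}$ moves $g_tp$. For $t'\neq t$, it fixes all pairs with first entry $g_{t'}e$, since $g_tD\not\subseteq\supp_G(g_{t'}e)$. By taking products, we see that every subset of $\{g_tp\}$ is exactly the set of those $g_tp$ moved by some $h\in J$. This subset is determined by the $G$-type of $(C,hC)$. So there are at least $2^{m^{2\rho+1}}$ $G$-types of tuples of length $2|C|$. A binary language allows only $2^{O(m^{2\rho})}$, a contradiction for large $m$.
\end{proof}

\section{All closed supergroups}\label{sec:induction}

We show by induction on $r$, for all admissible structures at once, that there are finitely many classes of $r$-similarity.

Let $X=X^-+X^+$ be an $H$-indiscernible $2$-block sequence. Let $X_0$ be a $G$-indiscernible $2$-block sequence with the $G$-type of $X^-$. Then $X$ and $X_0$ have the same $H$-type. Let $\M^\dagger$ be the disjoint union of $\M^X$ and $\M^{X_0}$, with a unary predicate for each half. It is admissible.

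By Lemma~\ref{lem:backforth}, there is a bijection between the halves which preserves $H$-types over the respective sequences. Let $H^\dagger$ be the closed group generated by $H^X\times H^{X_0}$ and the resulting exchange of the halves. It does not depend on the bijection, and it preserves validity. Its coordinates are those of the two halves.

Until the proof of Theorem~\ref{thm:main}, we assume the following.
\begin{itemize}
\item $H$ and $H'$ are $r$-similar.
\item The same $2$-block sequences $X$ are $H$-indiscernible and $H'$-indiscernible.
\item For each such $X$, the groups $H^\dagger$ and $H'^\dagger$ are $r$-similar.
\end{itemize}
Our goal is to show that $H$ and $H'$ are $(r+1)$-similar.

\begin{lemma}\label{lem:twoblocks}
Let $y\subseteq\Z_{r+1}$ be a finite down-set. In an $H'$-indiscernible sequence of distinct coordinates over $y$, only one $H$-type over $y$ occurs infinitely often.
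\end{lemma}
\begin{proof}
Suppose that two types do. Choose a tuple $S$ of points whose support contains $y$, and pairs marking the terms of the sequence. By Ramsey's theorem, compactness and conjugation, these can be chosen so that the sequence of pairs is $H'$-indiscernible over $S$. Another application of Ramsey's theorem and compactness gives a $2$-block sequence $X$, $H'$-indiscernible over $S$, such that $S$ lies in $M^X$ and the two blocks mark coordinates of different $H$-types over $y$. We shall show that $X$ is $H$-indiscernible over $y$, a contradiction.

Form $\M^\dagger$ for this $X$. Daggers indicate notions for $H^\dagger$, and validity refers to $H$. Let $J$ be the closed group generated by $H^\dagger$ and $H'^\dagger$. Put
\[
Y=\supp^\dagger(S)\cap\Z^\dagger_{r+1}.
\]

\textbf{Claim:} $Y$ is valid.

Let $S_0$ be a flat tuple in $M^{X_0}$ with the $G$-type and the left colours of $S$. Since $X$ is $H'$-indiscernible over $S$, some $h'\in H'^\dagger$ sends $S$ to $S_0$. Then $Y_0=h'Y$ is valid. Enumerate $Y$, and put $e=Y_0\cap\Z_r^\dagger$. The type of $Y_0$ over $\acl_J(e)$ is an imaginary in $\acl_J(e)$. So by Proposition~\ref{prop:covers}, there is $h\in H^\dagger$ such that $hY$ and $Y_0$ have the same $J$-type over $\acl_J(e)$.

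If $Y_0=e$, we are done. Otherwise, every $z\in Y_0\setminus e$ has $J$-rank at most one over $e$, by Lemma~\ref{lem:rank}. It is not $J$-algebraic over $Y_0\setminus\{z\}$, since it is not $H^\dagger$-algebraic over this set. Hence these coordinates are $J$-independent over $e$. By Lemma~\ref{lem:moves}, we can pass from $Y_0$ to $hY$ by steps which replace one such coordinate $z$ by a $J$-twin $z'$ over all the others.

The groups $J$ and $H^\dagger$ have the same orbits on pairs of coordinates. By Ramsey's theorem, $z$ and $z'$ are therefore terms of an $H^\dagger$-indiscernible sequence. If they are distinct, its kernel is $\dn z\setminus\{z\}$. By (C3) and Corollary~\ref{cor:gluing}, each step preserves validity. So $hY$, and hence $Y$, is valid.

\medskip
Choose a valid tuple $T$ in $M^X$ with $Y\subseteq\supp^\dagger(T)$. We may include in $T$ a pair continuing $X$ to the left. Then $\supp(T)$, computed in $\M$, contains the kernel of $X$. It therefore contains $\supp(S)\cap\supp(X)$, because $X$ is $H'$-indiscernible over $S$. It remains to show that $y\subseteq\supp(T)$.

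Let $z\in y$, and choose $s\in S$ with $z\in\supp(s)$. Apply Lemma~\ref{lem:pullback} to the inclusion of $M^X$ into $M$, obtaining $\hat z\in\acl^\dagger(s)$. As in that lemma, every $H^\dagger$-conjugate of $\hat z$ is the trace on one half of some $M_{z'}$ with $z'\in Hz$. The comparison of ranks in Section~\ref{sec:naming} gives $\wt^\dagger(\hat z)\leq\wt(z)\leq r+1$. Thus $\supp^\dagger(\hat z)\subseteq Y$, and $\hat z\in\acl^\dagger(T)$.

By (C2) and compactness, there are arbitrarily many points with the $H$-type of $s$ over $TX$ whose supports in $\M$ meet pairwise inside $\supp(T)$. After shrinking the blocks, any finite number of them lie in $M^X$. So $s$ begins an $H^X$-indiscernible sequence over $T$ with the same intersection property. It is indiscernible over $\hat z$, so all its terms lie in $\hat z$. Hence $z\in\supp(T)$.
\end{proof}

We still have to exclude finitely many exceptional terms. The difficulty is that a coordinate can be algebraic over others for $G$ without being so for $H$.

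\begin{lemma}\label{lem:generic}
There is a map $f\colon M\to M$ preserving both $H$-types and $H'$-types such that $fz\notin\acl_G(fy)$ for every finite down-set $y\subseteq\Z$ and every coordinate $z\notin y$.
\end{lemma}

Here $f$ acts on coordinates through the pairs marking them, in the same way for both groups.

\begin{proof}
Let $T\subseteq\Z$ be a finite down-set, and take the maps $h_t\in H$ of Lemma~\ref{lem:grid}. The number of elements of $\Z$ which are $G$-algebraic over $|T|$ given ones is at most a constant $c$. Fix $z\in T$ and all entries of $t$ except $t(z)$. Then the image of $\{z'\in T:z'\not\geq z\}$ is fixed, while $h_tz$ takes $n$ values. At most $c$ of them are $G$-algebraic over that image. So for $n>c|T|$, some $h_t$ has the required property inside $T$.

By compactness, the charts which are $H$-equivalent to $\M$ and have this property form a non-empty compact $G$-invariant set. It contains a $G^*$-invariant chart. By similarity, this chart is also $H'$-equivalent to $\M$. Let $f$ embed it into $\M$.
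\end{proof}

\begin{lemma}\label{lem:single}
Let $y\subseteq\Z_{r+1}$ be a finite down-set, and let $z\notin y$ be a coordinate with $\dn z\setminus\{z\}\subseteq y$. If $z'$ has the same $H'$-type as $z$ over $\acl_{H'}(y)$, then $z$ and $z'$ have the same $H$-type over $y$.
\end{lemma}
\begin{proof}
After applying $f$, we may assume that $z\notin\acl_G(y)$. Let $\tau$ and $\tau'$ be the $H$-types of $yz$ and $yz'$.

By Lemma~\ref{lem:twoblocks} and compactness, the number of terms outside the infinitely recurring type in that lemma is bounded in terms of $|y|$. Fix $n$ greater than twice this bound. Let $\Omega$ be the set of $n$-tuples which begin an $H'$-indiscernible sequence over $y$ of distinct $H'_y$-conjugates of $z$. Each member of $\Omega$ has a \emph{majority type}, namely the $H$-type over $y$ of more than half its entries.

Put $\bar a\approx\bar b$ if $\bar a\bar b$ begins such a sequence, and take the generated equivalence relation. It is $H'_y$-invariant and preserves majority types. For a generating pair, the class lies in $\acl_{H'}(y\bar a)\cap\acl_{H'}(y\bar b)=\acl_{H'}(y)$. So \emph{the majority type depends only on the $H'$-type over $\acl_{H'}(y)$}. The same holds over $fy$.

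Let $\bar a\in\Omega$ have entries with the $H'$-type of $z$ over $\acl_{H'}(y)$, and fix an index $i$. We claim that $a_i$ has an $H'$-twin of type $\tau'$ over $y$ and the other entries. Choose $g\in H'$ fixing $\acl_{H'}(y)$ with $gz'=a_i$, and put $\bar b=g^{-1}\bar a$. By Lemma~\ref{lem:generic}, $fz'$ begins a non-constant $G$-indiscernible sequence over $fy$ and $(fb_j)_{j\neq i}$. Its initial $n$-tuple $\bar c$ has majority type $\tau'$.

The map $f$ is elementary for the reduct given by $H'$. So there is a tuple $\bar d$ such that $f\bar d$ has the same $H'$-type over $f(y\bar b)$ and the same $\approx$-class as $\bar c$. Since $f$ preserves $H$-types, $\bar d$ has majority type $\tau'$, and so does $g\bar d$. An entry of $g\bar d$ of type $\tau'$ is the required twin.

Start with the initial $n$-tuple of a non-constant $G$-indiscernible sequence over $y$ beginning with $z$. Its majority type is $\tau$. Replace its entries one at a time by twins of type $\tau'$. This preserves its $H'$-type over $\acl_{H'}(y)$, and hence its majority type. Therefore $\tau=\tau'$.
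\end{proof}

\begin{proposition}\label{prop:step}
$H$ and $H'$ are $(r+1)$-similar.
\end{proposition}
\begin{proof}
Let $y,z$ be as in Lemma~\ref{lem:single}, with $z\in\Z_{r+1}$. An $H'$-indiscernible sequence over $y$ containing $z$ is also $H$-indiscernible over $y$. To see this, extend it to a dense index set and change an increasing tuple one entry at a time, applying Lemma~\ref{lem:single} with the other entries added to $y$. Our assumptions are symmetric in $H$ and $H'$. So for such coordinates, the relation $\equiv_{\acl(y)}$ is the same for both groups.

Let $\bar z$ enumerate a finite down-set in $\Z_{r+1}$, and let $e$ be its subtuple in $\Z_r$. The other entries are maximal. By Lemma~\ref{lem:moves}, the relation $\bar z\equiv_{\acl(e)}\bar z'$ is generated by moving one of them over the algebraic closure of all the others. Hence this relation is also the same for $H$ and $H'$. As a relation on all such tuples, it is invariant under the closed group $J$ which they generate. It has finitely many classes for given $e$ and given length, so the class $u$ of $\bar z$ lies in $\acl_J(e)$.

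Let $h'\in H'$. By Proposition~\ref{prop:covers}, there is $h\in H$ with $h(e,u)=h'(e,u)$. Then $h\bar z$ and $h'\bar z$ lie in the same class, and hence in the same $H$-orbit. By symmetry, $H\bar z=H'\bar z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The finite case is trivial, so let $\M$ be admissible. There are finitely many classes of $0$-similarity. Indeed, only finitely many families of coordinates occur, $G$ has finitely many orbits on pairs of coordinates from each, and there are finitely many relevant sets $P$ and charts up to the action of $G^*$.

Suppose that every admissible structure has finitely many classes of $r$-similarity. There are finitely many $G$-types of $2$-block sequences. So the closed supergroups of $G$ can be divided into finitely many classes such that any two groups in one class satisfy the three assumptions of this section. By Proposition~\ref{prop:step}, there are finitely many classes of $(r+1)$-similarity.

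Finally, let $H$ and $H'$ be $\rho$-similar, and let $J$ be the closed group they generate. Let $\bar a$ be a tuple of points, and let $e$ enumerate its support. Only finitely many tuples of this length have this support, so $\bar a\in\acl_J(e)$. Since $\Z_\rho=\Z$, Proposition~\ref{prop:covers} gives $H\bar a=H'\bar a$. Both groups are closed, so $H=H'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Adding unary predicates for the types over finitely many parameters preserves admissibility. So we may assume that $\M$ is admissible and that the interpreted structure $\mathcal N$ has domain $U/{\simeq}$, where $U\subseteq M^k$ and $\simeq$ are $G$-invariant. After adding a dummy entry to the tuples, all classes are countably infinite.

Equip $U$ with the orbits of $G$ on $U$ and on $U^2$. This structure is homogeneous, because $\M$ is binary. It is finitely bounded: consistency of equalities between entries is checked on three tuples, and embeddability of the resulting structure on $b_0$ tuples. The closure of the image of $G^*$ shows that it is admissible.

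For a closed supergroup $K$ of $\Aut(\mathcal N)$, consider all permutations of $U$ which preserve $\simeq$ and induce an element of $K$. They form a closed group containing the automorphism group of $U$, and this group induces all of $K$. By Theorem~\ref{thm:main}, there are only finitely many such groups.
\end{proof}

\end{document}
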